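\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\XX}{\mathcal X}
\newcommand{\TT}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent{\sc Step #1.}\ }
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\title{A Cs\"org\H{o}--R\'ev\'esz law\\ for random multiplicative functions in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M(x)$ be the summatory function of a Rademacher or Steinhaus random
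multiplicative function, and put $\sigma^2=6/\pi^2$ or $\sigma^2=1/2$,
respectively. We prove that, almost surely,
\[
\limsup_{x\to\infty}\frac{|M(x+h)-M(x)|}{\sqrt{2h(\log(x/h)+\log\log x)}}=\sigma
\]
for every function $h=h(x)$ such that $x/h$ is nondecreasing and
\[
\exp\bigl((\log\log x)^{10}\bigr)\le h\le
x\exp\bigl(-10\sqrt{\log\log x\,\log\log\log x}\bigr).
\]
The upper bound holds for all these lengths simultaneously. This solves a problem
of Shala, who obtained the lower bound up to a constant in a smaller range and
asked for a matching upper bound in any range. For $h=x^\theta$, we also find
the almost sure asymptotics of the largest increment. The proofs rest on
concentration of the full predictable quadratic variation of the martingale
indexed by the largest prime factor.
\end{abstract}

\noindent\textit{Key words:} Cs\"org\H{o}--R\'ev\'esz law; predictable quadratic
variation; random Euler products; random multiplicative functions; short intervals.

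\smallskip
\noindent\textit{2020 Mathematics Subject Classification:}
Primary: 60F15; Secondary: 11K65, 11N25, 60G42.

\section{Introduction and main results}

Let $f(p)$, for $p$ prime, be independent random variables, uniformly distributed
on a set $\TT$. In the Rademacher model, $\TT=\{-1,1\}$, and $f$ is extended
multiplicatively to the squarefree integers and by zero to the others. In the
Steinhaus model, $\TT$ is the unit circle, and $f$ is extended completely
multiplicatively. Put
\[
M(x)=\sum_{n\le x}f(n),\qquad
(\kappa,\sigma^2)=\begin{cases}(6/\pi^2,\,6/\pi^2)&\text{in the Rademacher model},\\
(1,\,1/2)&\text{in the Steinhaus model}.\end{cases}
\]
Thus $\kappa$ is the density of the support of $f$. We denote the $j$-fold
iterated logarithm by $\log_j$.

This paper concerns the almost sure size of the increments $M(x+h)-M(x)$.
Shala \cite{Shala} showed that, almost surely,
\begin{equation}\label{eq:shala}
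\limsup_{x\to\infty}\frac{|M(x)-M(x-h)|}{\sqrt{h\log(x/h)}}>0
\end{equation}
if $h=h(x)$ is smooth, increasing and concave, and
$x^{11/15}\le h\le x/(\log x)^c$ with $c>2\log2-1$. In \cite[Section~1.2]{Shala}
he asked for the corresponding upper bound in any regime of $h$, and also about
lower bounds for longer intervals. We prove both bounds, with the exact constant,
in a range that extends his at both ends.

The independent case indicates what to expect. Let $S_n$ be a simple random walk.
Suppose that $h_n\le n$ and $n/h_n$ are nondecreasing and that
$h_n/\log n\to\infty$. The Cs\"org\H{o}--R\'ev\'esz law \cite[Chapter~3]{CR}
asserts that, almost surely,
\[
\limsup_{n\to\infty}\frac{|S_{n+h_n}-S_n|}{\sqrt{2h_n(\log(n/h_n)+\log_2n)}}=1 .
\]
For $M$, increments over disjoint intervals are dependent. Moreover, when
$h=x^\theta$, the upper bound requires Gaussian tails down to probabilities of
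order $x^{\theta-1}$. This is far beyond the accuracy of the known central limit
theorems.

\subsection{Main results}

\subsubsection{The law for the increments}
Put $\Lambda(x,h)=\log(x/h)+\log_2x$ and
\[
h_-(x)=\exp\bigl((\log_2x)^{10}\bigr),\qquad
h_+(x)=x\exp\bigl(-10\sqrt{\log_2x\,\log_3x}\bigr).
\]
All the results below hold in both models.

\begin{theorem}[Cs\"org\H{o}--R\'ev\'esz law]\label{thm:main}
Suppose that, for large $x$, the function $x/h(x)$ is nondecreasing and
$h_-(x)\le h(x)\le h_+(x)$. Then, almost surely, with $h=h(x)$,
\[
\limsup_{x\to\infty}\frac{|M(x+h)-M(x)|}{\sqrt{2h\Lambda(x,h)}}
=\limsup_{x\to\infty}\frac{\re\bigl(\zeta(M(x+h)-M(x))\bigr)}{\sqrt{2h\Lambda(x,h)}}
=\sigma
\]
for every $\zeta\in\TT$.
\end{theorem}

In particular, the normalized Rademacher increments have upper limit $\sqrt6/\pi$
and lower limit $-\sqrt6/\pi$.

\subsubsection{Uniform bounds and the largest increment}
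The upper bound needs no regularity and holds for all lengths at once.

\begin{theorem}\label{thm:uniform}
Almost surely, for every $\varepsilon>0$, all sufficiently large $x$ and all
$0<h\le h_+(x)$,
\[
|M(x+h)-M(x)|\le(\sigma+\varepsilon)\sqrt{2h\Lambda(x,h)}+\exp\bigl(2(\log_2x)^9\bigr).
\]
\end{theorem}

The last term is $o(\sqrt h)$ when $h\ge h_-(x)$. For intervals of polynomial
length, the extreme values appear in every sufficiently distant dyadic block.

\begin{theorem}\label{thm:max}
For each fixed $0<\theta<1$, almost surely,
\[
\lim_{X\to\infty}\ \max_{X\le x\le2X}\frac{|M(x+X^\theta)-M(x)|}{\sqrt{X^\theta\log X}}
=\sigma\sqrt{2(1-\theta)} .
\]
\end{theorem}

Theorem~\ref{thm:main} needs some restriction at each end. Its upper limits vanish
for $h=o(\log x)$, by the trivial bound. They also vanish for
$x(\log_2x)^{-1/3}\le h\le x$, by \eqref{eq:dpc} below. Furthermore, $\sqrt h$
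ceases to be the typical size of an increment once $\log(x/h)=o(\sqrt{\log_2x})$
\cite{CaichShort,HSX}. Our condition on $\log(x/h)$ comes within a factor
$10\sqrt{\log_3x}$ of that transition. We do not locate the exact boundary of the
law at either end.

\subsection{Historical background}

\subsubsection{Distributional results}
Chatterjee and Soundararajan \cite{CS} proved the first central limit theorem in
short intervals, and Soundararajan and Xu \cite{SX} widened its range by
martingale methods. Caich \cite{CaichShort} found the transition at
$\log(x/h)\asymp\sqrt{\log_2x}$ in the low moments. Harper, Soundararajan and Xu
\cite{HSX} showed that Steinhaus increments remain Gaussian across this
transition, with a smaller variance. Zhu and Zhang \cite{ZZ} treat the
corresponding Rademacher problem.

\subsubsection{Almost sure results}
For the full sum, Durkan and Pearce-Crump \cite{DPC} proved that, almost surely,
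\begin{equation}\label{eq:dpc}
M(x)\ll\sqrt x(\log_2x)^{1/4+\varepsilon}.
\end{equation}
Verreault \cite{Verreault} refined this bound. The exponent $1/4$ is optimal by a
theorem of Harper \cite{HarperLarge}. For the increments in our range,
\eqref{eq:dpc} loses roughly a factor $\sqrt{x/h}$. The closest earlier result on
increments is \eqref{eq:shala}. Table~\ref{tab} lists the work on short intervals,
with R and S denoting the two models.

\begin{table}[ht]\centering\small
\caption{Results on increments of length $h$.}\label{tab}
\begin{tabular}{@{}p{51mm}lp{80mm}@{}}\toprule
Work&Model&Result\\\midrule
Chatterjee--Soundararajan \cite{CS}&R&Gaussian limit for $x^{1/5}\log x\ll h=o(x/\log x)$.\\
Soundararajan--Xu \cite{SX}&R, S&Gaussian limit up to $h=x/(\log x)^c$, $c>2\log2-1$.\\
Caich \cite{CaichShort}&R, S&First moment $o(\sqrt h)$ if $\log(x/h)=o(\sqrt{\log_2x})$.\\
Harper--Soundararajan--Xu \cite{HSX}&S&Gaussian limit whenever $h\to\infty$ and $h=o(x)$.\\
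Shala \cite{Shala}&R, S&The almost sure lower bound \eqref{eq:shala}.\\\bottomrule
\end{tabular}
\end{table}

Our starting point is the paper of Buraczewski and Iksanov \cite{BI}. They obtain
the exact constant in the law of the iterated logarithm for the full Rademacher
sum by normalizing it with its full predictable quadratic variation. Their upper
bound applies an exponential inequality to the whole martingale. Their lower bound
selects endpoints successively through thin prime layers, given that large
covariances form a sparse graph. We follow this scheme and replace their nested
sets by weights. The martingale itself goes back to Harper \cite{HarperMart},
sparse covariance graphs to \cite{HarperLarge}, and exponential inequalities with
predictable bounds were used in this setting by Caich \cite{CaichUpper}.

In \cite{BI} the quadratic variation has no deterministic equivalent. Our main task
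is to show that in short intervals it is concentrated, strongly enough for a union
bound over all intervals.

\subsection{Notation and organization of the proof}
The letters $p,q$ denote primes. We write $P(n)$ for the largest prime factor of
$n$, with $P(1)=1$, and $\Omega(n)$ for the number of prime factors with
multiplicity. The $k$-fold divisor function is $\tau_k$. The \emph{$j$ largest
prime factors} of $n$ are counted with multiplicity, and are all of them if
$\Omega(n)<j$. We put $\|Z\|_k=(\E|Z|^k)^{1/k}$.

Let $\FF_y$ and $\FF_{y-}$ be generated by the $f(p)$ with $p\le y$ and $p<y$,
respectively. We identify a martingale with its differences $d=(d_p)$. These are
bounded, vanish for large $p$, are $\FF_p$-measurable, and satisfy
$\E(d_p\mid\FF_{p-})=0$. Each martingale comes with specified
$\FF_{p-}$-measurable \emph{majorants} $b_p\ge|d_p|$. Put
\[
S(d)=\sum_pd_p,\qquad b(d)=\max_pb_p,\qquad
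\br{d,d'}_y=\sum_{p\le y}\E\bigl(d_p\overline{d'_p}\mid\FF_{p-}\bigr).
\]
Call $d$ \emph{standard} if $d_p=\sum_{e\ge1}f(p)^ea_{p,e}$ with
$\FF_{p-}$-measurable coefficients. In the Rademacher model we require that only
$e=1$ occurs and that the coefficients are real. For standard martingales and
$\zeta\in\TT$,
\begin{equation}\label{eq:real}
\br{\re\zeta d,\re\zeta d'}_y=(\sigma^2/\kappa)\re\br{d,d'}_y .
\end{equation}

Given a large $X$ and a small $\delta>0$, we always write
\[
L=\log X,\quad \ell=\log L,\quad m=\log(1/\delta),\quad \Lambda=m+\ell,\qquad
Z(x,\delta)=\frac{M(xe^\delta)-M(x)}{\sqrt{x\delta}} .
\]
We distinguish two overlapping cases, each with a range $\mathcal R$ of endpoints:
\begin{align*}
&\text{\emph{long case}:}&&9\sqrt{\ell\log\ell}\le m\le L^{1/7},&&\mathcal R=[X,X^2];\\
&\text{\emph{short case}:}&&m\ge L^{1/8},\quad\delta X\ge\exp(\ell^9),&&\mathcal R=[X,X\exp(\Lambda^{-3})].
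\end{align*}
Terms $o(\cdot)$ are deterministic, refer to $X\to\infty$, and are uniform in
$\delta$ and in the endpoints.

Section~\ref{sec:nt} contains the deterministic estimates. Sections~\ref{sec:upper}
and~\ref{sec:lower} derive the theorems from Propositions~\ref{prop:var}
and~\ref{prop:cov}, which describe the predictable variations and covariations.
Appendix~\ref{app:long} proves these propositions in the long case. There the
covariation is itself written as a martingale, and the exponential inequality is
applied a second time. Appendix~\ref{app:short} treats the short case, where the
decomposition by the largest prime is iterated to handle the smooth integers.

\section{Number-theoretic estimates}\label{sec:nt}

We use Mertens' estimates without further mention.

\begin{lemma}\label{lem:nt}
\textup{(a)} For $3\le a\le b$ and real $\xi$, with an absolute $c>0$,
\[
\sum_{a<p\le b}p^{-1-i\xi}=\int_{\log a}^{\log b}\frac{e^{-i\xi u}}u\dd u
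+O\bigl((1+|\xi|)e^{-c\sqrt{\log a}}\bigr).
\]
\textup{(b)} For $T\ge2$ and $v\ge T^2$, we have
$\sum_{v\le p\le ve^{1/T}}1/p\ll1/(T\log v)$.

\noindent\textup{(c)} For $v\ge1$ and $y\ge2$, with $\beta=1/(2\log y)$,
\[
\sum_{\substack{n\le v\\P(n)\le y}}1\ll v^{1-\beta},\qquad
\sum_{\substack{n>v\\P(n)\le y}}\frac1n\ll v^{-\beta}\log y,\qquad
\sum_{\substack{n>v\\P(n)\le y}}\frac1{n^2}\ll v^{-1-\beta}.
\]
\textup{(d)} An interval of length $h\to\infty$ contains at most $(\kappa+o(1))h$
integers of the support of $f$. If it lies in $[1,v]$, their number is
$\kappa h+O(\sqrt v)$.
\end{lemma}
\begin{proof}
Part (a) follows by partial summation from the prime number theorem
\cite[Theorem~6.9]{MV}, and (b) from the Brun--Titchmarsh inequality. The first
bound in (c) is \cite[Theorem~III.5.1]{Ten}, and partial summation gives the other
two. For (d), sieve by the squares of the primes below a large constant, and see
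\cite[Theorem~2.2]{MV}.
\end{proof}

In the next two lemmas, $X$ is large, $2\le h\le X$, and $I\subset(X,2X]$ is an
interval of length at most $h$. It contains at most $2h/d$ multiples of any
$d\le h$, and at most one multiple of any $d>h$. The first lemma uses Landreau's
factorization device \cite{Landreau}.

\begin{lemma}\label{lem:landreau}
Let $w\ge3$, $J\ge6w$ and $K\ge2$ be integers, and let $h\ge X^{1/w}$. Then
\[
\#\{n\in I:\Omega(n)>J\}\ll hL^2e^{-J/(8w)},\qquad
\sum_{n\in I}\tau_K(n)^2\le2hK^{6w}(2L)^{K^{6w}}.
\]
\end{lemma}
\begin{proof}
Start with the prime factors of $n$, and merge two factors whenever their product
is at most $h$. At the end, each factor is prime or at most $h$, and any two have
product exceeding $h$. Hence there are at most $2w+3\le3w$ factors.

If $\Omega(n)>J$, some factor $d$ has $\Omega(d)\ge J/(3w)\ge2$, so $d\le h$. The
number of such $n$ is at most $2h\sum_{d\le h}(3/2)^{\Omega(d)-J/(3w)}/d$, which
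gives the first bound. Next, $\tau_K$ is submultiplicative and
$\tau_a\tau_b\le\tau_{ab}$. Therefore
$\tau_K(n)^2\le K^{6w}\sum_{d\mid n,\,d\le h}\tau_{K^{6w}}(d)$, and summing over $n$
gives the second bound.
\end{proof}

\begin{lemma}\label{lem:top}
Let $h\le X^{1/8}$, and let $J\ge2$ be an integer with $y=h^{1/J}\ge2$. One can
remove $O(\sqrt h\,ye^{-J/4})$ integers from $I$ so that the following holds, with
an absolute constant $C_0$. For every $j\ge J$, at most $2h(C_0\log h/(jL))^j$ of
the remaining integers have their $2j$ largest prime factors of product at most
$h^2$.
\end{lemma}
\begin{proof}
Remove the multiples of $d^2$ for all $d$ with $P(d)\le y$ and
$\sqrt h/y<d\le\sqrt h$. Lemma~\ref{lem:nt}(c) bounds their number as stated. If a
remaining integer is divisible by $d^2$ with $P(d)\le y$, then $d\le\sqrt h$, since
otherwise $d$ has a divisor in the removed range.

Let $n$ be an integer to be counted. Deleting its $2j$ largest prime factors leaves
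a cofactor exceeding $X/h^2$, all of whose primes are at most $h^{1/j}\le y$. The
distinct primes of this cofactor therefore have product exceeding $X/h^3$, and any
$j$ of them have product at most $h$. Summing over ordered $j$-tuples of these
distinct primes, we get
\[
\sum\log p_1\cdots\log p_j\ge(L-4\log h)^j\ge(L/2)^j .
\]
The sum of the left side over all such $n$ is at most
$2h(\sum_{p\le h^{1/j}}(\log p)/p)^j\le2h(C\log h/j)^j$.
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

We first bound the increments over a dyadic family of intervals on the logarithmic
scale, and then pass to all intervals by chaining. The arithmetic input is the
following proposition, proved in the appendices.

\begin{proposition}\label{prop:var}
In both cases there are standard martingales $d(x)$, $x\in\mathcal R$, and an event
$\GG=\GG(X,\delta)$ with $\PP(\GG^c)\ll\Lambda^{-3}$, such that the following holds.
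For each $x\in\mathcal R$, the bounds
\[
|Z(x,\delta)-S(d(x))|\le5,\qquad b(d(x))\le\Lambda^{-2},\qquad
\br{d(x),d(x)}_\infty\le\kappa+o(1)
\]
hold on $\GG$ outside an event of probability $O(e^{-3\Lambda})$. In the short case,
$\GG$ is the sure event.
\end{proposition}

We also use two classical inequalities.

\begin{lemma}\label{lem:exp}
For a real martingale $d$ and $t,v,b>0$,
\begin{align}
\PP\Bigl(S(d)\ge t,\ \sum_pb_p^2\le v\Bigr)&\le e^{-t^2/(2v)},\label{eq:azuma}\\
\PP\bigl(S(d)\ge t,\ \br{d,d}_\infty\le v,\ b(d)\le b\bigr)&\le e^{-t^2/(2v+2bt)}.\label{eq:freedman}
\end{align}
\end{lemma}
\begin{proof}
By Hoeffding's lemma, $\exp(\lambda S(d)-\lambda^2\sum b_p^2/2)$ has mean at most
one. Taking $\lambda=t/v$ gives \eqref{eq:azuma}. For \eqref{eq:freedman}, apply
Freedman's inequality \cite[Theorem~1.6]{Freedman} to $(d_p\1_{\{b_p\le b\}})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform} and of the upper bound in Theorem~\ref{thm:main}]
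Fix $0<\eta<1$ and a positive integer $r$.

\step1 There is a finite set of directions $\zeta\in\TT$ over which
$|Z(x,\delta)|\le(1+\eta)\max_\zeta\re\zeta Z(x,\delta)$. Hence
Proposition~\ref{prop:var}, \eqref{eq:real} and \eqref{eq:freedman} give
\begin{equation}\label{eq:tail}
\PP\bigl(\GG\cap\{|Z(x,\delta)|>(1+\eta)^2\sigma\sqrt{2\Lambda}\}\bigr)
\ll_\eta e^{-(1+\eta)\Lambda},\qquad x\in\mathcal R .
\end{equation}

\step2 Consider the pairs $s\in2^{-j}\mathbb Z$, $\delta=i2^{-j}$, where $j\ge1$
and $1\le i\le2^{r+1}$, that satisfy
\[
\delta e^s\ge\exp((\log s)^9),\qquad \log(1/\delta)\ge9\sqrt{\log s\,\log_2s}.
\]
We claim that, almost surely, all these pairs with $s$ sufficiently large obey
\begin{equation}\label{eq:grid}
|M(e^{s+\delta})-M(e^s)|\le(1+\eta)^2\sigma\sqrt{2\delta e^s\log(s/\delta)}.
\end{equation}
Let $2^n\le s<2^{n+1}$. If $\log(1/\delta)\le2^{n/7}$, use the long case with
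$X=\exp(2^n)$. Otherwise use the short case with $X=e^s$. In either case
$\Lambda\le\log(s/\delta)$ and $\Lambda=(n+j)\log2+O_r(1)$. For given $n,j$, there
are $O_r(2^{n+j})$ pairs and $O_r(1)$ nontrivial events $\GG$. By \eqref{eq:tail},
the probability that \eqref{eq:grid} fails for one of these pairs is
\[
\ll_{\eta,r}2^{-\eta(n+j)}+(n+j)^{-3}.
\]
This is summable over $(n,j)$, and the claim follows from the Borel--Cantelli lemma.

\step3 Let $x$ be large, let $h\le h_+(x)$, and put $h_0=\exp((\log_2x)^9)$. We may
assume that $h>h_0^2-1$, as the theorem is trivial otherwise. Choose $j$ with
$2^r\le2^j\log(1+h/x)<2^{r+1}$, and let $j_1$ be the largest integer with
$x2^{-j_1}\ge2h_0$. For $j\le k\le j_1$, round $\log x$ and $\log(x+h)$ down to
multiples of $2^{-k}$.

At level $j$ we obtain an interval covered by \eqref{eq:grid}, of logarithmic length
$(1+O(2^{-r}))h/x$. From level $k-1$ to level $k$, each endpoint moves by $0$ or
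$2^{-k}$. By \eqref{eq:grid}, these moves contribute
\[
\ll\sum_{k>j}\sqrt{x2^{-k}\log(2^k\log x)}\ll\sqrt{r2^{-r}}\sqrt{h\Lambda(x,h)} .
\]
After level $j_1$, only $O(h_0)$ integers remain. Thus
\[
|M(x+h)-M(x)|\le\bigl((1+\eta)^2\sigma+O(\sqrt{r2^{-r}})\bigr)\sqrt{2h\Lambda(x,h)}+O(h_0),
\]
with absolute implied constants. Letting $\eta\to0$ and $r\to\infty$ along
sequences proves Theorem~\ref{thm:uniform}, and with it the upper bound in
Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}

We need about $e^\Lambda$ intervals whose martingales are nearly orthogonal at all
times, apart from a sparse set of pairs. They are supplied by the next proposition,
also proved in the appendices.

\begin{proposition}\label{prop:cov}
Put $\rho=\Lambda^{-7/4}$ in the long case and $\rho=L^{-5}$ in the short case.
There are a deterministic set $\XX\subset\mathcal R\cap[X,X^{1+\Lambda^{-3}}]$ with
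$\log|\XX|\sim\Lambda$ and standard martingales $d(x)$, $x\in\XX$, such that the
bounds
\begin{gather*}
Z(x,\delta)-S(d(x))=o(\sqrt\Lambda),\qquad b(d(x))\le\Lambda^{-2},\qquad
\br{d(x),d(x)}_\infty=\kappa+o(1),\\
\#\bigl\{x'\in\XX:\sup_y|\br{d(x),d(x')}_y|>\rho\bigr\}\le e^{o(\Lambda)}
\end{gather*}
hold simultaneously for all $x\in\XX$, outside an event of probability
$O(\Lambda^{-3})$ in the long case and $O(e^{-\Lambda})$ in the short case.
\end{proposition}

The following lemma is a weighted form of the endpoint selection in
\cite[Section~4]{BI}. Its proof uses the standard truncated second moment method
for exponential martingales.

\begin{lemma}\label{lem:select}
Fix $0<\eta<1$. Let $\Lambda\to\infty$, and let $N,\Delta,\epsilon,\rho$ be
deterministic, with $\log N\sim\Lambda$, $1\le\Delta\le e^{o(\Lambda)}$,
$\epsilon\to0$ and $0\le\rho\le1/\Lambda$. Let $d^1,\dots,d^N$ be real martingales,
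and let $\mathcal H$ be the event that, for every $i$,
\[
b(d^i)\le\frac1\Lambda,\qquad|\br{d^i,d^i}_\infty-1|\le\epsilon,\qquad
\#\{j\ne i:\sup_y\br{d^i,d^j}_y>\rho\}\le\Delta .
\]
Then, for some $c=c(\eta)>0$,
\[
\PP\bigl(\mathcal H\cap\{\max_iS(d^i)<(1-\eta)^2\sqrt{2\Lambda}\}\bigr)\ll\Lambda\rho+e^{-c\Lambda}.
\]
\end{lemma}
\begin{proof}
The majorants and the brackets up to $p$ are $\FF_{p-}$-measurable. Set all
differences to zero from the first prime at which the first condition, the bound
$\br{d^i,d^i}_p\le1+\epsilon$, or the third condition with $y\le p$ fails for some
$i$. This changes nothing on $\mathcal H$. We may therefore assume that these three
upper bounds hold surely.

Put $\lambda=(1-\eta)\sqrt{2\Lambda}$ and $R=e^{(1-\eta)\Lambda}$, so that
$\lambda d^i_p=o(1)$. Give the index $i$ the weight $\prod_{p\le y}(1+\lambda d_p^i)$
at time $y$. Freeze this weight at the first time $y_i$, possibly infinite, at which
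it exceeds $R$. The final weight $W_i$ satisfies $\E W_i=1$ and $0<W_i\le2R$. Put
$W=N^{-1}\sum_iW_i$.

\step1 The variable
\[
W_iW_j\prod_{p\le\min(y_i,y_j)}\bigl(1+\lambda^2\E(d_p^id_p^j\mid\FF_{p-})\bigr)^{-1}
\]
has mean one. By $1+t\le e^t$, it is at least $e^{-\lambda^2\rho}W_iW_j$ whenever
$\sup_y\br{d^i,d^j}_y\le\rho$. For each $i$, the products $W_iW_j$ with the other
indices $j$ sum to at most $2R(\Delta+1)W_i$. Hence
$\E W^2\le e^{\lambda^2\rho}+2R(\Delta+1)/N$, and Chebyshev's inequality gives
\begin{equation}\label{eq:W}
\PP(W<1/2)\ll\Lambda\rho+e^{-\eta\Lambda/2}.
\end{equation}

\step2 Write $v_p=\E((d_p^i)^2\mid\FF_{p-})$. By Taylor's formula,
\[
\E\bigl((1+\lambda d_p^i)^{1+\eta}\mid\FF_{p-}\bigr)
\le\exp\bigl((1+o(1))\eta(1+\eta)\lambda^2v_p/2\bigr).
\]
Since $\sum v_p\le1+\epsilon$, the frozen weights satisfy
\[
\E[W_i\1_{\{y_i<\infty\}}]\le R^{-\eta}\E W_i^{1+\eta}
\le\exp\bigl(-\eta^3(1-\eta)\Lambda+o(\Lambda)\bigr).
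\]

\step3 Put $\mu=\eta\lambda$. Taylor's formula also gives
\[
\E\bigl((1+\lambda d_p^i)e^{-\mu d_p^i}\mid\FF_{p-}\bigr)\le e^{-av_p},\qquad
a=\lambda\mu-\mu^2/2-C\sqrt\Lambda .
\]
Thus $\prod_p(1+\lambda d_p^i)\cdot\exp(a\br{d^i,d^i}_\infty-\mu S(d^i))$ has mean
at most one. On the event $\mathcal A$ in the statement we have
$S(d^i)<(1-\eta)\lambda$, so the exponent is at least $\mu^2/2-o(\Lambda)$.
Consequently,
\[
\E[W_i\1_{\mathcal A}\1_{\{y_i=\infty\}}]\le e^{-\mu^2/2+o(\Lambda)}.
\]
With Step~2, this gives
$\PP(\mathcal A\cap\{W\ge1/2\})\le2\E[W\1_{\mathcal A}]\ll e^{-c\Lambda}$. It remains
to add \eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: the lower bounds]
Fix $\zeta\in\TT$ and $0<\eta<1$.

\step1 Apply Lemma~\ref{lem:select} to the martingales $\sigma^{-1}\re\zeta d(x)$
from Proposition~\ref{prop:cov}, with $\rho/\kappa$ in place of $\rho$. By
\eqref{eq:real},
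\begin{equation}\label{eq:block}
\PP\Bigl(\max_{x\in\XX}\re\zeta Z(x,\delta)<(1-\eta)^3\sigma\sqrt{2\Lambda}\Bigr)\ll_\eta
\begin{cases}\Lambda^{-3/4}&\text{in the long case},\\L^{-4}&\text{in the short case}.\end{cases}
\end{equation}

\step2 We next find blocks on which $h(x)/x$ is almost constant, by the argument of
Borel's growth lemma. Put $\varphi(u)=\Lambda(x,h(x))$, where $u=\log_2x$. This
function is eventually increasing and tends to infinity. There are arbitrarily large
$u$ with
\begin{equation}\label{eq:borel}
\varphi\bigl(u+\varphi(u)^{-3}\bigr)\le\varphi(u)+1/\varphi(u).
\end{equation}
Otherwise, start from a large $u_0$ and put $u_{j+1}=u_j+\varphi(u_j)^{-3}$. Then
$\varphi(u_j)^2\ge2j$, so $(u_j)$ is bounded while $\varphi(u_j)\to\infty$, which is
impossible.

\step3 For $u$ as in \eqref{eq:borel}, take $X=\exp(e^u)$ and $\delta=h(X)/X$. One
of the two cases applies, and $\Lambda=\varphi(u)$. Every $x\in\XX$ has
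$u\le\log_2x\le u+\Lambda^{-3}$. Hence $h(x)\sim x(e^\delta-1)$ and
$\Lambda(x,h(x))\sim\Lambda$. By Theorem~\ref{thm:uniform}, almost surely,
\[
M(x+h(x))-M(xe^\delta)=o\bigl(\sqrt{h(x)\Lambda}\bigr)
\]
uniformly on $\XX$. The probabilities in \eqref{eq:block} tend to zero along a
sequence of such $u$, so the complementary events occur infinitely often almost
surely. The upper limit in the direction $\zeta$ is therefore at least
$(1-\eta)^3\sigma$. Let $\eta\to0$ along a sequence, and let $\zeta$ run through a
countable dense subset of $\TT$. The upper bound extends the conclusion to every
$\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
The upper bound follows from Theorem~\ref{thm:uniform}. For the lower bound, apply
the short case of \eqref{eq:block} with $X_j=e^{\sqrt j}$ and
$\delta_j=X_j^{\theta-1}$. The exceptional probabilities are $O(j^{-2})$, so almost
surely only finitely many exceptions occur. Let $X_{j-1}\le X\le X_j$ with $j$
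large. The points $x$ of the set $\XX$ attached to $(X_j,\delta_j)$ lie in $[X,2X]$.
They satisfy $x(e^{\delta_j}-1)\sim X^\theta$, and $\Lambda\sim(1-\theta)\log X$.
Theorem~\ref{thm:uniform} again allows us to adjust the length of the interval, and
we let $\eta\to0$.
\end{proof}

\appendix

\section{Long intervals: proof of Propositions~\ref{prop:var} and~\ref{prop:cov}}\label{app:long}

Put $T=e^{20\Lambda}$, $D=e^{\sqrt L}$ and $Y=X^3$. Since $\Lambda\le2L^{1/7}$, we
have $\log D\ge\Lambda^3$. Lemma~\ref{lem:nt}(a) and integration by parts give
\begin{equation}\label{eq:osc}
\sum_{a<p\le b}p^{-1-i\xi}\ll\frac1{|\xi|\log a},\qquad0<|\xi|\le2T,\quad\log a\ge\Lambda^3 .
\end{equation}

\subsection{The martingales}
Define
\[
F_y(t)=\sum_{P(n)\le y}\frac{f(n)}{n^{1/2+it}}=\prod_{p\le y}E_p(t),\qquad
K(t)=\int_0^\delta e^{(1/2+it)u}\dd u,\qquad K_T=K\1_{[-T,T]}.
\]
Here $E_p(t)$ is $1+f(p)p^{-1/2-it}$ in the Rademacher model and
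$(1-f(p)p^{-1/2-it})^{-1}$ in the Steinhaus model. A subscript $y-$ restricts to
primes below $y$. Note that $|K(t)|\ll\min(\delta,1/|t|)$. For $x\in[X,X^2]$ and
$D<p\le Y$, put
\[
d_p(x)=\frac1{2\pi\sqrt\delta}\int(F_p-F_{p-})(t)K_T(t)x^{it}\dd t,\qquad
d_p^0(x)=\frac1{\sqrt{x\delta}}\sum_{\substack{x<n\le xe^\delta\\P(n)=p}}f(n),
\]
and let both vanish for the other primes. These are standard martingales.

By the truncated Perron formula, the coefficient of $f(n)$ in $d_p(x)-d_p^0(x)$ is
\[
\ll\frac1{\sqrt{n\delta}}\sum_{v\in\{x,xe^\delta\}}\min\Bigl(1,\frac1{T|\log(v/n)|}\Bigr).
\]
Separate the $n$ with $|\log(v/n)|\le T^{-1/2}$, and use $\sum_{P(n)\le Y}1/n\ll L$
for the rest. Orthogonality gives the first of the bounds
\begin{equation}\label{eq:perron}
\sum_p\E|d_p(x)-d_p^0(x)|^2\ll e^{-9\Lambda},\qquad
\E|Z(x,\delta)-S(d(x))|^2\ll e^{-9\Lambda}.
\end{equation}
The second follows because, by Lemma~\ref{lem:nt}(c), only $O(xe^{-\sqrt L/2})$
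integers $n\le2x$ have $P(n)\le D$. By \eqref{eq:perron} and Lemma~\ref{lem:nt}(d),
\begin{equation}\label{eq:means}
\E\br{d(x),d(x)}_Y=\kappa+o(1),\quad\E|d_p(x)|^2\le\Lambda^{-4},\quad
\E\br{d(x),d(x')}_y\ll e^{-4\Lambda},
\end{equation}
where the last bound assumes $|\log(x/x')|\ge\delta$.

As majorants we take $b_p=Cp^{-1/2}\int_{-T}^T|F_{p-}(t)|\dd t$ for $D<p\le Y$.
They do not depend on $x$. Since $\E|F_Y(t)|^2\ll L$, Doob's inequality yields
\begin{equation}\label{eq:major}
\E\max_pb_p\ll D^{-1/2}T\sqrt L\ll e^{-\Lambda}.
\end{equation}

\subsection{The covariation as a martingale}
Put $\omega(\xi)=\min(L,1/|\xi|)\1_{\{|\xi|\le2T\}}$, so that $\int\omega\ll\Lambda$.
Define
\begin{align*}
U_y(s,\xi)&=\frac1\delta\int(F_yK_T)(t+\xi)\,\overline{(F_yK_T)(t)}\,e^{ist}\dd t,\\
\Gamma(s)&=\sum_{q\le Y}\ \sum_{r\in\mathbb Z\setminus\{0\}}\frac{r^2}{q^{|r|}(\log q)^2}
\int\omega(\xi)\,|U_{q-}(s-r\log q,\xi)|^2\dd\xi .
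\end{align*}
The next lemma controls all covariations at a given logarithmic distance by one
random variable, wherever the intervals lie in the block.

\begin{lemma}\label{lem:second}
For $x,x'\in[X,X^2]$ and $D\le y\le Y$, put $C_y=\br{d(x),d(x')}_y$ and
$s=\log(x/x')$. Then, with an absolute $c>0$,
\[
\PP\bigl(|C_y-\E C_y|>\Lambda^{-4},\ \Gamma(s)\le2\Lambda^{-11}\bigr)\ll e^{-c\Lambda^2}.
\]
\end{lemma}
\begin{proof}
Put $\Phi_p=F_p(t+\xi)\overline{F_p(t)}$ and $z_p=\E[E_p(t+\xi)\overline{E_p(t)}]$.
Thus $z_p$ equals $1+p^{-1-i\xi}$ or $(1-p^{-1-i\xi})^{-1}$. Since $\E E_p(t)=1$,
\[
C_y=\frac1{4\pi^2\delta}\iint K_T(t+\xi)\overline{K_T(t)}\,x^{i\xi}e^{ist}
\sum_{D<p\le y}(z_p-1)\Phi_{p-}\dd t\dd\xi .
\]
Multiplying out the local factors, we find
\begin{equation}\label{eq:local}
\Phi_q-z_q\Phi_{q-}=\Phi_{q-}\sum_{r\ne0}\gamma_{q,r}(\xi)f(q)^rq^{-irt},
\qquad|\gamma_{q,r}(\xi)|\le2q^{-|r|/2}.
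\end{equation}
The coefficients are deterministic, and only $r=\pm1$ occur in the Rademacher
model. Also,
\[
\Phi_{p-}=\prod_{p'<p}z_{p'}+\sum_{q<p}(\Phi_q-z_q\Phi_{q-})\prod_{q<p'<p}z_{p'} .
\]
After substitution, the sum over $p$ telescopes, and we obtain
\begin{equation}\label{eq:secondmart}
C_y-\E C_y=\frac1{4\pi^2}\sum_{q<y}\sum_{r\ne0}f(q)^r
\int_{-2T}^{2T}x^{i\xi}w_q(\xi)\gamma_{q,r}(\xi)U_{q-}(s-r\log q,\xi)\dd\xi,
\end{equation}
where, with $a=\max(q,D)$,
\[
w_q(\xi)=\Bigl(\prod_{q<p\le a}z_p\Bigr)\Bigl(\prod_{a<p\le y}z_p-1\Bigr).
\]
The first factor is $O(\log a/\log q)$, and the second is $O(L/\log a)$. The second
is also $O(1/(|\xi|\log a))$. If $|\xi|\log a\ge1$, this follows from
\eqref{eq:osc} on taking logarithms. Otherwise, bound the product trivially up to
$e^{1/|\xi|}$ and use \eqref{eq:osc} beyond that point. Hence
$w_q(\xi)\ll\omega(\xi)/\log q$.

The terms of \eqref{eq:secondmart}, indexed by $q$, are martingale differences. By
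the Cauchy--Schwarz inequality in $r$ and $\xi$, they have majorants whose squares
sum to $O(\Lambda\Gamma(s))$. Apply \eqref{eq:azuma} to the real and imaginary
parts, with both signs.
\end{proof}

Write $\Gamma=\Gamma^-+\Gamma^+$, according as $q\le T^2$ or $q>T^2$. The constant
in the definition of $h_+$ comes from the next lemma.

\begin{lemma}\label{lem:plus}
We have $\PP(\sup_s\Gamma^+(s)>\Lambda^{-11})\ll\Lambda^{-3}$.
\end{lemma}
\begin{proof}
Let $z$ run through the $O(\Lambda)$ numbers $T^{2^j}\le Y$, $j\ge1$, and let
$\Gamma_z$ be the part of $\Gamma$ with $z<q\le z^2$.

\step1 Place the mass $r^2q^{-|r|}$ at $s-r\log q$ for each such $q$ and each
$r\ne0$. Every interval $A$ of length $1/T$ receives mass $O(1/(T\log z))$. This
follows from Lemma~\ref{lem:nt}(b) for $|r|=1$, while the other masses total
$O(1/z)$. For a smooth function $U$ we have
$\sup_A|U|^2\le2T\int_A(|U|^2+T^{-2}|U'|^2)$. Therefore,
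\[
\sup_s\Gamma_z(s)\ll\frac1{(\log z)^3}\iint\omega(\xi)
\max_{z\le y\le z^2}\bigl(|U_y(s,\xi)|^2+T^{-2}|\partial_sU_y(s,\xi)|^2\bigr)\dd s\dd\xi .
\]
By \eqref{eq:local}, $U_y$ and $\partial_sU_y$ become martingales in $y$ after
division by $\prod_{z<p\le y}z_p$, whose modulus is $\asymp1$. Given $\FF_z$, Doob's
inequality therefore lets us replace the maximum by the value at $y=z^2$. By
Plancherel's identity and the Cauchy--Schwarz inequality, the integral over $s$ is
then $\ll\delta^{-2}\int|F_{z^2}K_T|^4$. Since
$\E(|F_{z^2}(t)|^4\mid\FF_z)\ll|F_z(t)|^4$, we conclude that
\begin{equation}\label{eq:Bz}
\E\bigl(\sup_s\Gamma_z(s)\mid\FF_z\bigr)\ll\Lambda B_z,\qquad
B_z=\frac1{\delta^2(\log z)^3}\int|F_zK_T|^4\dd t .
\end{equation}

\step2 The mean of $B_z$ may be large, so we take a fractional moment. Euler product
computations of this kind appear in \cite{HarperHigh}. Let $0<\alpha\le1/2$ and
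$a=1+\alpha$. For $|t-t_0|\le1/\log z$,
\begin{equation}\label{eq:mixed}
\E|F_z(t_0)|^{2a-4}|F_z(t)|^4\ll
\exp\Bigl(\sum_{p\le z}\frac{a^2+\iota(a^2-a)\cos(2t_0\log p)}p\Bigr),
\end{equation}
where $\iota=1$ in the Rademacher model and $\iota=0$ in the Steinhaus model.
Indeed, expanding to second order shows that the mean of the local factor equals
one plus the summand, up to an error $O(|t-t_0|(\log p)/p+p^{-3/2})$. These errors
have bounded sum.

For $0<|t_0|\le T$, apply \eqref{eq:osc} to the primes with
$\log p>\Lambda^3+1/|t_0|$, and bound the other cosines by one. As $a^2-a\le3/4$,
the right side of \eqref{eq:mixed} is $\ll(\log z)^{a^2}\Lambda^3(1+1/|t_0|)^{3/4}$.

Partition $[-T,T]$ into intervals $A$ with lengths between $1/(2\log z)$ and
$1/\log z$, and let $t_0$ be an endpoint of $A$ of largest modulus. Since $a/2\le1$,
\[
\Bigl(\frac1{|A|}\int_A|F_z|^4\Bigr)^{a/2}
\le|F_z(t_0)|^{2a}\Bigl(1+\frac1{|A|}\int_A\frac{|F_z(t)|^4}{|F_z(t_0)|^4}\dd t\Bigr).
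\]
Subadditivity of $v\mapsto v^{a/2}$ now gives
\[
\E B_z^{a/2}\ll\Lambda^3(\log z)^{a^2-2a+1}
\int\Bigl(\frac{\min(\delta,1/|t|)^2}\delta\Bigr)^a\Bigl(1+\frac1{|t|}\Bigr)^{3/4}\dd t
\ll\Lambda^3e^{\alpha^2\ell-\alpha m}.
\]

\step3 Choose $\alpha=\min(1/2,m/(2\ell))$. If $m\le\ell$, then
$\alpha m-\alpha^2\ell=m^2/(4\ell)\ge20\log\ell$ and $\Lambda\le2\ell$. If $m>\ell$,
then $\alpha m-\alpha^2\ell\ge\Lambda/8$. In both cases
$\E B_z^{a/2}\ll\Lambda^{-17}$. By \eqref{eq:Bz}, the conditional Jensen inequality
and subadditivity, $\E(\sup_s\Gamma^+(s))^{a/2}\ll\Lambda^{-15}$. Markov's
inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:minus}
We have $\E\Gamma^-(0)\ll\delta^{1/2}\Lambda^6$ and
$\sum_{|j|\le e^\Lambda}\E\Gamma^-(j\delta)\ll\Lambda^5$.
\end{lemma}
\begin{proof}
Define $U^0$ as $U_{q-}$, with $K$ in place of $K_T$. We have
$\E|F_{q-}(t)|^4\ll(\log q)^6$, $\int|K|^2\ll\delta$ and $\int|K-K_T|^2\ll1/T$. The
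Cauchy--Schwarz inequality therefore gives
\[
\E|U_{q-}(s,\xi)-U^0(s,\xi)|^2\ll(\log q)^6/(\delta T)\le(\log q)^6e^{-19\Lambda},
\]
which is negligible in both assertions. Next,
\[
U^0(s,\xi)=\sum_{P(nn')<q}\frac{f(n)\overline{f(n')}}{\sqrt{nn'}}\,n^{-i\xi}
k_\xi\Bigl(s-\log\frac n{n'}\Bigr),\qquad
k_\xi(s)=\frac1\delta\int K(t+\xi)\overline{K(t)}e^{ist}\dd t .
\]
By Plancherel's identity, $k_\xi$ is $O(1)$ and vanishes outside $[-\delta,\delta]$.
Write $n=gu$ and $n'=gv$ with $(u,v)=1$. The sum over $g$ costs $O(\log q)$, and
terms with different products $uv$ are orthogonal. Hence
\begin{equation}\label{eq:uv}
\E|U^0(s,\xi)|^2\ll(\log q)^2\sum_{\substack{P(uv)<q\\|s-\log(u/v)|\le\delta}}\frac{\tau_2(uv)}{uv}.
\end{equation}
Summed over $s$ in a progression of difference $\delta$, this is $O((\log q)^6)$.
The second assertion follows, since $\sum_{q\le T^2}(\log q)^4/q\ll\Lambda^4$.

Now let $s=r\log q$ with $r\ne0$. By symmetry, assume $r>0$. Given $v$, the integer
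$u$ lies within $2\delta q^rv$ of $q^rv$, and differs from it because $q\nmid u$.
Thus the sum of $1/(uv)$ over the range in \eqref{eq:uv} is $O(\delta\log q)$. Also
$\sum_{P(uv)<q}\tau_2(uv)^2/(uv)\ll(\log q)^8$. By the Cauchy--Schwarz inequality,
\eqref{eq:uv} is $O(\delta^{1/2}(\log q)^7)$, and the first assertion follows.
\end{proof}

\subsection{Completion of the proofs}
Call an integer $j$ with $|j|\le e^\Lambda$ \emph{bad} if
$\Gamma^-(j\delta)>\Lambda^{-11}$. Let $\GG$ be the event that
$\max_pb_p\le\Lambda^{-2}$, that $\sup_s\Gamma^+(s)\le\Lambda^{-11}$, that $0$ is
not bad, and that at most $\Lambda^{19}$ integers are bad. Since
$m/\log\Lambda\to\infty$, the last two lemmas and \eqref{eq:major} give
$\PP(\GG^c)\ll\Lambda^{-3}$. Proposition~\ref{prop:var} now follows from
\eqref{eq:perron}, \eqref{eq:means} and Lemma~\ref{lem:second} with $x'=x$ and
$y=Y$.

For Proposition~\ref{prop:cov}, take $\XX=\{Xe^{j\delta}:0\le j<e^\Lambda/\Lambda^3\}$.
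To control all times $y$ we use thin prime layers. For each $x\in\XX$,
\eqref{eq:means} lets us divide $(D,Y]$ into $O(\Lambda^4)$ deterministic layers, on
each of which $\E\br{d(x),d(x)}$ increases by at most $2\Lambda^{-4}$.

Apply Lemma~\ref{lem:second} at all layer boundaries, for all $x,x'\in\XX$. The
exceptional probabilities sum to $O(e^{-\Lambda})$. On the rest of $\GG$, we have
$\br{d(x),d(x)}_Y=\kappa+o(1)$, and this bracket increases by $O(\Lambda^{-4})$ on
each layer. If $x'\ne x$ and $\delta^{-1}\log(x/x')$ is not bad, then
$\br{d(x),d(x')}_y\ll\Lambda^{-4}$ at the boundaries. Within a layer, the
Cauchy--Schwarz inequality shows that it changes by $O(\Lambda^{-2})$. Hence its
modulus never exceeds $\rho$. This leaves at most $\Lambda^{19}+1$ exceptional $x'$
for each $x$. Finally, \eqref{eq:perron} gives $|Z(x,\delta)-S(d(x))|\le1$ on all of
$\XX$ with probability $1-O(e^{-8\Lambda})$.\qed

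\section{Short intervals: proof of Propositions~\ref{prop:var} and~\ref{prop:cov}}\label{app:short}

In this appendix, put
\[
h=2\delta X,\quad H=X/h,\quad G=\min(h,H),\quad D=G^{1/\ell^2},\quad
J=\lfloor\ell^{-4}\log G\rfloor,\quad w=\lfloor\sqrt\ell\rfloor .
\]
For large $X$, we have
\begin{equation}\label{eq:sizes}
\Lambda\sim\log H,\qquad D\ge\exp(\ell^7),\qquad J\ge\ell^5-1,\qquad L^{O(J)}=D^{o(1)}.
\end{equation}
For $x\in\mathcal R$, let $I=I(x)$ be the set of integers in $(x,xe^\delta]$ that
belong to the support of $f$. This interval lies in $(X,2X]$ and has length at most
$h$. We write $f(B)=\sum_{n\in B}f(n)$.

There are two ranges. In \emph{range 1}, $h\ge X^{1/w}$, and we call $n\in I$
\emph{regular} if $\Omega(n)\le J$. In \emph{range 2}, $h<X^{1/w}$, and we call $n$
regular if its $2J$ largest prime factors have product exceeding $h^2$. Let $j(n)$
be the least $j$ such that the $j$ largest prime factors of $n$ have product
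exceeding $h$. In both ranges, regular integers satisfy $j(n)\le J$.

We use three moment inequalities. For $k\ge2$,
\begin{align}
\|S(d)\|_k^2&\le2k\sum_p\|d_p\|_k^2,\label{eq:rio}\\
\|S(d)\|_k&\le k\Bigl\|\Bigl(\sum_p|d_p|^2\Bigr)^{1/2}\Bigr\|_k,\label{eq:burk}\\
\|f(B)\|_{2k}^2&\le\sum_{n\in B}\tau_{2k-1}(n)\qquad(k\text{ an integer}).\label{eq:hyper}
\end{align}
The first holds for complex martingales, by \cite[Theorem~2.1]{Rio} applied to the
real and imaginary parts. The second holds for martingales with values in a Hilbert
space \cite[Theorem~3.1]{Burkholder}. The third is
\cite[Probability Result~2.3]{HarperHigh}.

\subsection{The irregular integers}

\begin{lemma}\label{lem:tree}
For $B\subset I$ and $k\ge2$, we have $\|f(B)\|_k^2\le\sum_{n\in B}(2k)^{j(n)}$.
\end{lemma}
\begin{proof}
Let $A_g$ be the sum of $f(n/g)$ over those $n\in B$ whose $\Omega(g)$ largest prime
factors have product $g$. If $g>h$, this sum has at most one term. If $g\le h$, then
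$A_g=\sum_pf(p)A_{gp}$, where $p$ does not exceed any prime factor of $g$. The
summands are martingale differences, so \eqref{eq:rio} gives
$\|A_g\|_k^2\le2k\sum_p\|A_{gp}\|_k^2$. Iterate, starting from $g=1$.
\end{proof}

\begin{lemma}\label{lem:irregular}
The set $B_0$ of irregular integers in $I$ satisfies $|B_0|=o(h)$ and
$\PP(|f(B_0)|>2\sqrt h)\ll H^{-10}$.
\end{lemma}
\begin{proof}
In range 1, we have $J\ge L^{1/9}$ and $\log H\le w\log G$. Take
$k=\lceil\ell^6\rceil$, so that $(2k)^{6w}=L^{o(1)}$. Lemma~\ref{lem:landreau} and
the Cauchy--Schwarz inequality give
\[
|B_0|\le\sum_{n\in B_0}\tau_{2k-1}(n)\le he^{-J/(20w)} .
\]
By \eqref{eq:hyper}, the probability is at most $e^{-kJ/(20w)}$, and
$kJ/w\ge\frac12\ell\log H$.

In range 2, we have $G=h$, and $y=h^{1/J}$ satisfies $\log y\sim\ell^4=o(J)$. So
Lemma~\ref{lem:top} removes $o(\sqrt h)$ integers, which we estimate trivially. Let
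$B$ be the rest of $B_0$. For $n\in B$, let $j\ge J$ be maximal such that the $2j$
largest prime factors of $n$ have product at most $h^2$. Then $j(n)\le j+1$. With
$k=JL/(2e^2C_0\log h)\asymp L/\ell^4$, Lemma~\ref{lem:top} gives
\[
|B|\le\sum_{n\in B}(2k)^{j(n)}\le4kh\sum_{j\ge J}e^{-2j}\le he^{-J}.
\]
By Lemma~\ref{lem:tree}, $\PP(|f(B)|>\sqrt h)\le e^{-Jk/2}$, and $Jk\gg\ell L$.
\end{proof}

\subsection{The regular integers}
Write a regular integer as $n=p_1^{e_1}p_2^{e_2}\cdots$ with $p_1>p_2>\cdots$. Its
\emph{rank} is the least $r$ with $p_1^{e_1}\cdots p_r^{e_r}>D$, and this product is
its \emph{head}. The rank is at most $J$. Let $B_r=B_r(x)$ be the set of regular
integers of rank $r$ in $I(x)$. Call two sets $I=I(x)$ and $I'=I(x')$
\emph{unrelated} if every ratio $n/n'$, with $n\in I$ and $n'\in I'$, has numerator
greater than $D$ in lowest terms.

\begin{lemma}\label{lem:pairs}
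Suppose that $I'=I$, or that we are in range 1 and $I,I'$ are unrelated. Let
$\mathcal E\subset I\times I'$ be any set of pairs of distinct regular integers with
equal heads. Then
\[
\Bigl\|\sum_{(n,n')\in\mathcal E}f(n)\overline{f(n')}\Bigr\|_L\le hD^{-1/3}.
\]
\end{lemma}
\begin{proof}
A head has at most $2h/D$ multiples in $I'$, so $|\mathcal E|\ll h^2/D$. Write
$n=gu$ and $n'=gv$ with $(u,v)=1$. If $I=I'$, then $g\le h$ and $u>H$. Thus $u>D$
under either hypothesis.

\step1 Each term is a monomial $\prod_{p\mid uv}f(p)^{e_p}$ with $0<|e_p|\le2L$. In
the Rademacher model all $e_p$ equal one. Group the terms by the largest prime that
occurs and by its exponent. By \eqref{eq:rio} and the Cauchy--Schwarz inequality
over the exponent, the squared norm of the sum is at most $O(L^2)$ times the sum of
the squared norms of the groups. Remove the common factor from each group and
repeat, putting constant terms in a group of their own. After $r$ steps,
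\begin{equation}\label{eq:classes}
\Bigl\|\sum_{\mathcal E}f(n)\overline{f(n')}\Bigr\|_L^2
\le L^{O(r)}\sum_{\mathcal C}\Bigl\|\sum_{\mathcal C}f(n)\overline{f(n')}\Bigr\|_L^2 .
\end{equation}
Here a class $\mathcal C$ prescribes the $r$ largest distinct primes of $uv$ (all of
them, if there are fewer) and their exponents.

\step2 In range 1, take $r=2J$. A class then fixes the monomial, which arises from
at most $4^J$ pairs $(u,v)$. Hence \eqref{eq:classes} is at most
$L^{O(J)}\sum_{u,v}N(u,v)^2$, where $N(u,v)=\#\{g:(gu,gv)\in\mathcal E\}$. For $u>h$
we have $N(u,v)\le1$, so these terms total at most $|\mathcal E|$. For $u\le h$ we
have $N(u,v)\le2h/u$. The fractions $v/u$ lie in an interval of length $O(1/H)$, so
only $O(1+U^2/H)$ of them have $U<u\le2U$. Summing over dyadic $U$ between $D$ and
$h$, we get
\[
\sum_{u,v}N(u,v)^2\ll\frac{h^2}D+\frac{h^2}{D^2}+\frac{h^2L}H\ll\frac{h^2}D .
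\]

\step3 In range 2, take $r=4J$. Divide each class into at most $16^J$ subclasses by
recording which of the prescribed primes divide $u$. Let $t>h^2$ be the product of
the $2J$ largest prime factors of $n$. Since $g\le h$, the divisor $t/(t,g)$ of $u$
exceeds $h$. Hence the $2J$ largest prime factors of $u$ have product exceeding $h$,
and the same is true of $v$.

A subclass either prescribes $u$ completely, or prescribes the $2J$ largest distinct
primes of one of $u,v$ with their exponents. It thus fixes a divisor greater than
$h$ of $n$ or of $n'$, and so fixes that integer. Lemma~\ref{lem:tree}, applied to
the other integer, bounds the squared norm of the subclass by $(2L)^J$ times its
cardinality. Hence \eqref{eq:classes} is at most $L^{O(J)}|\mathcal E|$.

In both ranges the squared norm is at most $L^{O(J)}h^2/D$, and \eqref{eq:sizes}
completes the proof.
\end{proof}

\begin{lemma}\label{lem:rank}
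We have $\sum_{r\ge2}|B_r|=o(h)$ and $\sum_{r\ge2}\|f(B_r)\|_L\le\sqrt h/L$.
\end{lemma}
\begin{proof}
Let $n\in B_r$ with $r\ge2$, and put $y=D^{1/(r-1)}$. Deleting the first $r-1$ prime
powers of $n$ leaves a cofactor exceeding $X/D\ge h$, all of whose primes are at most
$y$. So $n$ has a divisor in $(h/y,h]$ composed of such primes. Since
$\log h/\log y\ge(r-1)\ell^2$, Lemma~\ref{lem:nt}(c) gives
$|B_r|\ll hLe^{-(r-1)\ell^2/2}$. Hence $|B_r|\le he^{-r\ell^2/5}$, which proves the
first assertion.

For $0\le i\le r$, group the $n\in B_r$ by the product $g$ of their first $i$ prime
powers. Let $A_g$ be the sum of $f(n/g)$ over a group, and put $Q_i=\sum_g|A_g|^2$.
For $i<r$, we have $A_g=\sum_p\sum_ef(p)^eA_{gp^e}$, where $p$ is smaller than every
prime factor of $g$. This expresses the vector $(A_g)_g$ as a sum of martingale
differences whose squared lengths total at most $2LQ_{i+1}$. By \eqref{eq:burk},
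$\|Q_i\|_{L/2}\le2L^3\|Q_{i+1}\|_{L/2}$.

Now $Q_0=|f(B_r)|^2$, while $Q_r-|B_r|$ is a sum of the form in
Lemma~\ref{lem:pairs}. Therefore,
\[
\|f(B_r)\|_L^2\le L^{4r}h\bigl(e^{-r\ell^2/5}+D^{-1/3}\bigr).
\]
Sum the square roots over $2\le r\le J$ and use \eqref{eq:sizes}.
\end{proof}

\subsection{Completion of the proofs}
For a deterministic set $B\subset B_1(x)$, define a standard martingale by
\[
d_p^B=\frac1{\sqrt{x\delta}}\sum_{\substack{n\in B\\P(n)=p}}f(n)
=\frac1{\sqrt{x\delta}}\sum_ef(p)^eA_{p^e},\qquad
b_p=\frac1{\sqrt{x\delta}}\sum_e|A_{p^e}|,
\]
where $A_{p^e}$ is the sum of $f(n/p^e)$ over the $n\in B$ with head $p^e$. This sum
has at most $2h/D$ terms, so Lemma~\ref{lem:tree} gives
$\|A_{p^e}\|_L\le\sqrt hD^{-1/3}$. For $B'\subset B_1(x')$, the quantity
$\delta\sqrt{xx'}\br{d^B,d^{B'}}_y$ is the sum of $f(n)\overline{f(n')}$ over the
pairs in $B\times B'$ with equal heads and $P(n)\le y$.

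We use Lemma~\ref{lem:pairs} and Markov's inequality with exponent $L$, noting that
$D^{-L/12}$ is smaller than any fixed power of $1/X$. With probability
$1-O(X^{-10})$,
\begin{equation}\label{eq:shortvar}
b(d^B)\le\Lambda^{-2},\qquad\br{d^B,d^B}_\infty=\frac{|B|}{x\delta}+O(D^{-1/4}).
\end{equation}
In range 1, if $I(x)$ and $I(x')$ are unrelated, then with probability
$1-O(X^{-10})$,
\begin{equation}\label{eq:shortcov}
\sup_y|\br{d^B,d^{B'}}_y|\ll D^{-1/4}.
\end{equation}
Take $d(x)=d^{B_1(x)}$. Proposition~\ref{prop:var} follows from
\eqref{eq:shortvar}, Lemma~\ref{lem:nt}(d), and Lemmas~\ref{lem:irregular}
and~\ref{lem:rank}. We turn to Proposition~\ref{prop:cov}.

\step1 Start with the points $Xe^{j\delta}$, $0\le j<1/(\delta\Lambda^3)$. Their
intervals partition an interval $U\subset(X,2X]$ of length $|U|\gg X/L^3$. In
range 1, put $B(x)=B_1(x)$. In range 2, put $z=X^{1/\sqrt w}$ and
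$B(x)=\{n\in B_1(x):P(n)>z\}$. This restriction discards $o(|U|)$ integers in all,
because
\[
L\,\#\{n\in U:P(n)\le z\}\le\sum_{\substack{p\le z\\p^e\le2X}}
\Bigl(\frac{|U|}{p^e}+1\Bigr)\log p\ll|U|\log z+zL .
\]
By Lemma~\ref{lem:nt}(d) and Lemmas~\ref{lem:irregular} and~\ref{lem:rank}, the
ratio $|B(x)|/(x\delta)$ has average $\kappa+o(1)$, and it never exceeds
$\kappa+o(1)$. It therefore equals $\kappa+o(1)$ on a set $\XX$ containing at least
half of the points. By \eqref{eq:sizes}, $\log|\XX|\sim\Lambda$.

For $x\in\XX$, now take $d(x)=d^{B(x)}$. The set $B_1(x)\setminus B(x)$ has $o(h)$
elements. By \eqref{eq:shortvar} and \eqref{eq:freedman}, it contributes
$o(\sqrt\Lambda)$ to $Z(x,\delta)$, outside an event of probability
$O(e^{-3\Lambda})$. Together with Proposition~\ref{prop:var}, \eqref{eq:shortvar}
and a union bound, this gives the first three assertions.

\step2 In range 1, fix $x$. If $I(x)$ and $I(x')$ are not unrelated, then $I(x')$
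meets $(v/u)I(x)$ for some $u\le D$ and $v\le2u$. This happens for only
$O(D^2)=e^{o(\Lambda)}$ points $x'\in\XX$. For all other pairs we use
\eqref{eq:shortcov} and a union bound.

\step3 In range 2, we have $z>h$, so a prime $p>z$ divides at most one integer of
each interval. Put $R=\lceil2\sqrt w\rceil$. If fewer than $R$ primes occur as a
largest prime factor in both $B(x)$ and $B(x')$, then
$\sup_y|\br{d(x),d(x')}_y|\ll R/h=o(\rho)$.

Suppose that $R$ such primes exist. Given $x$, there are at most $(2h)^R$ choices
for these primes. There are at most $(2h)^R$ choices for the distances of their
multiples from the first integer after $x'$. These data determine that integer
modulo a number exceeding $z^R\ge X^2$, and hence determine $x'\in\XX$. So there are
at most $(2h)^{2R}=X^{o(1)}$ exceptional points. Since $\Lambda\sim L$ in this
range, the proof is complete.\qed

\end{document}
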